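\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}

\theoremstyle{definition}
\newtheorem{note}[thm]{Note}
\newtheorem{question}[thm]{Question}

\newcommand{\size}[1]{\left\vert {#1} \right\vert}
\newcommand{\seq}[1]{\langle {#1} \rangle}
\newcommand{\bv}[1]{[\![ {#1} ]\!]}
\newcommand{\p}{\mathcal{P}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AC}{\mathsf{AC}}
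\newcommand{\DC}{\mathsf{DC}}
\newcommand{\BPI}{\mathsf{BPI}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\sd}{\mathbin{\triangle}}

\title[Vitali sets and the prime ideal theorem]{A note on Vitali sets and the Boolean prime ideal theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Axiom of Choice, Automatic continuity, Boolean prime ideal theorem, Symmetric extension, Universal minimal flow, Vitali set}
\subjclass[2020]{Primary 03E25, 03E35; Secondary 37B05, 46A22}

\begin{document}

\begin{abstract}
We prove that the Boolean prime ideal theorem, even together with Dependent Choice, does not imply the existence of a Vitali set. This settles a problem left open by Kowalczyk and Zapletal, and no large cardinal is needed. In our model every additive map from a Banach space to a normed space is continuous, although the Hahn--Banach theorem holds. We also show that the Boolean prime ideal theorem is consistent with the real line being a countable union of countable sets. The main tool is that every symmetric extension obtained from the universal minimal flow of a discrete group satisfies the Boolean prime ideal theorem.
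\end{abstract}
\maketitle

\section{Introduction}
\emph{Vitali sets} and \emph{non-principal ultrafilters} over $\om$ are the two most familiar sources of non-measurable sets. A Vitali set is a subset of $\bbR$ meeting each coset of $\bbQ$ in exactly one point. Ultrafilters are supplied by the \emph{Boolean prime ideal theorem} $\BPI$, which is equivalent to the statement that every filter extends to an ultrafilter.

Halpern and L\'evy \cite{HL} proved that $\BPI$ does not imply the Axiom of Choice $\AC$, and Pincus \cite{P} showed that this remains true if Dependent Choice $\DC$ is added. However, the model used by Halpern and L\'evy contains a Hamel basis of $\bbR$, and hence a Vitali set (Beriashvili--Schindler--Wu--Yu \cite{BSWY}). On the other hand, a single non-principal ultrafilter over $\om$ does not yield a Vitali set; see Di Prisco--Todor\v{c}evi\'c \cite{DT} and Larson--Zapletal \cite{GST}. So the following question remains.

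\begin{question}\label{q:main}
Is $\ZF+\DC+\BPI$ consistent with the non-existence of Vitali sets?
\end{question}

The closest earlier result is due to Kowalczyk and Zapletal \cite{KZ}. From an inaccessible cardinal, they obtained a model of $\ZF+\DC$ which has no Vitali set and satisfies a fragment of $\BPI$. Their fragment suffices, for instance, to extend every $F_\sigma$ ideal on $\om$ to a maximal ideal. They left Question \ref{q:main} open, and singled out two special cases \cite[Questions 1.3 and 1.4]{KZ}: one with $\BPI$ replaced by ``$\p(\bbR)$ can be linearly ordered'', and one with $\BPI$ replaced by ``the density zero ideal extends to a maximal ideal''.

In Section \ref{sec4} we answer all three questions affirmatively.

\begin{thm}\label{t:main}
Suppose $V$ satisfies $\ZFC$, and let $\ka$ be an infinite cardinal. There is a symmetric extension of $V$, given by a c.c.c.\ forcing, in which the following hold:
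\begin{enumerate}
\item $\BPI$ and $\DC_\ka$.
\item There is no injection from $\bbR/\bbQ$ into $\p(\ka)$. In particular there is no Vitali set.
\end{enumerate}
Hence if $\ZFC$ is consistent, then so is $\ZF+\DC+\BPI+{}$``there is no Vitali set''.
\end{thm}

Our starting point is the symmetric system which Usuba \cite[Section 5]{U} used in his study of \L o\'s's theorem. It descends from Feferman's model \cite{F}; see also Blass \cite{B} and Hayut--Karagila \cite{HK}. In that system a group acts on a long sequence of generic sets by flipping their bits, and each name is supported by a small set of coordinates. A flip at a coordinate outside the support is invisible to the name. So choice fails along the whole sequence, while short families still have choice functions.

We keep these supports and this argument. But in Usuba's model the flips also rule out uniform ultrafilters over the cardinal at which choice fails, so two changes are needed. We use only finite flips, and we replace Cohen forcing by the clopen algebra $\bbB(\Gamma)$ of the universal minimal flow of the group $\Gamma$. The reason for the second change is the following theorem, proved in Section \ref{sec3}.

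\begin{thm}[In $\ZFC$]\label{t:bpi}
Let $\Gamma$ be any group and $\calF$ any normal filter of subgroups of $\Gamma$. Then every symmetric extension given by $\seq{\bbB(\Gamma),\Gamma,\calF}$ satisfies $\BPI$.
\end{thm}

The dynamical facts behind this theorem are classical and go back to Ellis \cite{E}. The proof adapts to names a standard argument for equivariant injectivity, as in Hamana \cite{Ha}. The theorem may be compared with Blass's characterization of $\BPI$ in permutation models by extreme amenability \cite{B2}. Here nothing is required of the group, because the forcing is adapted to it.

In Section \ref{sec5} we turn to functional analysis. Garnir \cite{G} and Wright \cite{W} observed that linear operators on Banach spaces are automatically continuous in Solovay's model \cite{S}. The Hahn--Banach theorem fails in that model. Combining Theorem \ref{t:main} with an argument of Larson and Zapletal \cite{LZ}, we find that one can have both.

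\begin{thm}\label{t:auto}
If $\ZFC$ is consistent, then so is $\ZF+\DC+\BPI$ together with the following statements:
\begin{enumerate}
\item Every additive map from a Banach space to a normed space is continuous.
\item $\bbR$ has no Hamel basis over $\bbQ$.
\item The only field automorphisms of $\bbC$ are the identity and conjugation.
\end{enumerate}
\end{thm}

In Section \ref{sec6} we apply Theorem \ref{t:bpi} to groups whose flows collapse cardinals. This shows that $\BPI$ is compatible with the main feature of the Feferman--L\'evy model \cite{FL}, and with the absence of uncountable well-orderable sets of reals as in Solovay's model.

\begin{thm}\label{t:fl}
If $\ZFC$ is consistent, then so is $\ZF+\BPI+{}$``$\bbR$ is a countable union of countable sets''${}+{}$``$\om_1$ is singular''${}+{}$``there is no Vitali set''.
\end{thm}

\begin{thm}\label{t:equi}
The following theories are equiconsistent:
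\begin{enumerate}
\item $\ZFC+{}$``there is an inaccessible cardinal''.
\item $\ZF+\DC+\BPI+{}$``$\om_1$ does not inject into $\bbR$''${}+{}$``there is no Vitali set''.
\end{enumerate}
\end{thm}

\section{Preliminaries}\label{sec2}
\textbf{The ground model $V$ of every forcing construction satisfies $\ZFC$. Results marked ``In $\ZF$'' use no choice beyond their stated hypotheses.}

We take $\BPI$ in the form that every Boolean algebra with $0\neq 1$ has an ultrafilter. It implies that every set can be linearly ordered, that every proper ideal of sets extends to a maximal ideal, and the Hahn--Banach theorem; see \cite{J}.

For an infinite cardinal $\mu$, the principle $\DC_\mu$ says the following. If $R\subseteq {}^{<\mu}Y\times Y$ and for every $s\in{}^{<\mu}Y$ there is $y$ with $\seq{s,y}\in R$, then there is $f:\mu\to Y$ with $\seq{f\restriction\xi,f(\xi)}\in R$ for all $\xi<\mu$. It implies choice for families indexed by $\mu$, and it implies $\DC=\DC_\om$.

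Let $\Fin$ be the group of finite subsets of $\om$ under symmetric difference $\sd$, and let $\p(\om)/\Fin$ be the set of its cosets in $\p(\om)$. A \emph{transversal} of $\p(\om)/\Fin$ is a subset of $\p(\om)$ meeting each coset in exactly one point. The next lemma is well known.

\begin{lemma}[In $\ZF$]\label{l:reduce}
There is an injection from $\p(\om)/\Fin$ into $\bbR/\bbQ$.
\end{lemma}
\begin{proof}
For $s\subseteq\om$ let $\phi(s)=\sum_{n\in s}1/n!$. If $s\sd t$ is finite, then $\phi(s)-\phi(t)$ is rational. Conversely, suppose that
\[
\phi(s)-\phi(t)=\sum_{n<\om}\varepsilon_n/n!
\]
is rational, where $\varepsilon_n\in\{-1,0,1\}$ is non-zero exactly when $n\in s\sd t$. For all large $N$, the number $y_N=N!\sum_{n>N}\varepsilon_n/n!$ is an integer with $\size{y_N}\le 1/N$, so $y_N=0$. Hence $\varepsilon_{N+1}=(N+1)y_N-y_{N+1}=0$ for all large $N$, and $s\sd t$ is finite.
\end{proof}

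Next we fix notation for symmetric extensions; a reference is \cite{J}. Let $\bbB$ be a complete Boolean algebra. We force with its non-zero elements, and $\bv{\varphi}$ is the Boolean value of $\varphi$ for the full generic extension. Suppose a group $\Gamma$ acts on $\bbB$ by automorphisms. The action extends to names by $g\dot x=\{\seq{g\dot y,gb}\mid\seq{\dot y,b}\in\dot x\}$. It fixes all check names, and
\[
g\bv{\varphi(\dot x_0,\dotsc,\dot x_n)}=\bv{\varphi(g\dot x_0,\dotsc,g\dot x_n)}.
\]
A \emph{normal filter} $\calF$ on $\Gamma$ is a non-empty family of subgroups closed under supergroups, finite intersections and conjugation. Put $\sym(\dot x)=\{g\in\Gamma\mid g\dot x=\dot x\}$. The class $\HS$ is defined by recursion: $\dot x\in\HS$ if $\sym(\dot x)\in\calF$ and every name appearing in $\dot x$ is in $\HS$. This class is closed under the action of $\Gamma$.

\begin{fact}
If $G$ is $(V,\bbB)$-generic, then $\HS^G=\{\dot x^G\mid\dot x\in\HS\}$ is a transitive model of $\ZF$ and $V\subseteq\HS^G\subseteq V[G]$.
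\end{fact}

We call $\HS^G$ a \emph{symmetric extension given by $\seq{\bbB,\Gamma,\calF}$}. For a sequence of names $\dot y_\xi$ $(\xi<\eta)$, we write $\seq{\dot y_\xi\mid\xi<\eta}^\bullet$ for the canonical name of the sequence of their values. It is fixed by any $g$ which fixes every $\dot y_\xi$.

Finally we need minimal idempotent ultrafilters. A subset $A$ of a group $\Gamma$ is \emph{syndetic} if finitely many left translates of $A$ cover $\Gamma$.

\begin{fact}[Ellis, in $\ZFC$; see \cite{HiS}]\label{f:ellis}
For every group $\Gamma$ there is an ultrafilter $u$ over $\Gamma$ such that for every $A\in u$, the set $\{g\in\Gamma\mid g^{-1}A\in u\}$ belongs to $u$ and is syndetic.
\end{fact}

Indeed, any idempotent $u$ in a minimal left ideal of the semigroup $\beta\Gamma$ will do. Membership in $u$ is the equation $u\cdot u=u$, and syndeticity is \cite[Theorem 4.39]{HiS}.

\section{The Boolean prime ideal theorem}\label{sec3}
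In this section we define $\bbB(\Gamma)$ and prove Theorem \ref{t:bpi}. Fix a group $\Gamma$ and an ultrafilter $u$ as in Fact \ref{f:ellis}. For $A\subseteq\Gamma$ put
\[
r(A)=\{g\in\Gamma\mid g^{-1}A\in u\},
\]
and let $\bbB=\bbB(\Gamma)$ be the range of $r$. The Stone space of $\bbB$ is the universal minimal flow of $\Gamma$, but we shall use only the following properties.

\begin{lemma}\label{l:alg}
\begin{enumerate}
\item $r:\p(\Gamma)\to\p(\Gamma)$ is a Boolean homomorphism, and $r(kA)=k\,r(A)$ for all $k\in\Gamma$ and $A\subseteq\Gamma$.
\item $r(b)=b$ for every $b\in\bbB$.
\item $\bbB$ is a subalgebra of $\p(\Gamma)$ on which $\Gamma$ acts by left translation, and $\bbB$ is a complete Boolean algebra.
\item Every non-empty $b\in\bbB$ is syndetic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $r$ is a homomorphism because $u$ is an ultrafilter. Also $g\in r(kA)$ if and only if $(k^{-1}g)^{-1}A\in u$, that is, $k^{-1}g\in r(A)$.

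(2) Applying Fact \ref{f:ellis} to a set or to its complement, we see that $A\in u$ if and only if $r(A)\in u$. Hence
\[
g\in r(r(A))\iff r(g^{-1}A)\in u\iff g^{-1}A\in u\iff g\in r(A).
\]

(3) The first part follows from (1). If $\mathcal X\subseteq\bbB$, then $r(\bigcup\mathcal X)$ is the least upper bound of $\mathcal X$ in $\bbB$, by (2) and the monotonicity of $r$.

(4) Let $b=r(A)$ and $g\in b$. Then $g^{-1}A\in u$, so $g^{-1}b=r(g^{-1}A)$ is syndetic. Hence $b$ is syndetic.
\end{proof}

Thus conditions and Boolean values are subsets of $\Gamma$. Finite meets, finite joins and complements in $\bbB$ are the set-theoretic ones, and two conditions are compatible exactly when they intersect.

To prove Theorem \ref{t:bpi}, we start with an arbitrary name for an ultrafilter. At each point of $\Gamma$ we consult a suitable translate of this name, and then we use $r$ to turn the answers into Boolean values.

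\begin{proof}[Proof of Theorem \ref{t:bpi}]
Let $G$ be $(V,\bbB)$-generic, and let $\seq{A,\le}\in\HS^G$ be a Boolean algebra with $0\neq1$. Take names $\dot A,\dot\le\in\HS$ for $A$ and its order, and put $H=\sym(\dot A)\cap\sym(\dot\le)\in\calF$. Let
\[
b_0=\bv{\seq{\dot A,\dot\le}\text{ is a Boolean algebra with }0\ne1}.
\]
Then $b_0\in G$, and $H$ fixes $b_0$. Since the full generic extension satisfies $\AC$, the maximum principle gives a name $\dot U$, not necessarily in $\HS$, such that $b_0$ forces that $\dot U$ is an ultrafilter of $\dot A$. For every $k\in H$, the condition $b_0=kb_0$ forces that $k\dot U$ is an ultrafilter of $\dot A$ as well.

In $V$, choose a representative from each right coset of $H$ in $\Gamma$. Every $g\in\Gamma$ is uniquely of the form $h(g)g_0$, with $h(g)\in H$ and $g_0$ a representative. Note that
\[
h(kg)=k\,h(g)\qquad(k\in H,\ g\in\Gamma).
\]
Let $D$ be the set of names appearing in $\dot A$. Then $D\subseteq\HS$, the set $D$ is closed under the action of $H$, and every element of $A$ has a name in $D$. For $\dot a\in D$ define
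\[
S(\dot a)=\{g\in\Gamma\mid g\in\bv{\dot a\in h(g)\dot U}\},\qquad m(\dot a)=r(S(\dot a))\in\bbB.
\]

\begin{claim}\label{c:equi}
$m(k\dot a)=k\,m(\dot a)$ for all $k\in H$ and $\dot a\in D$.
\end{claim}
\begin{proof}
For $g\in\Gamma$ we have
\[
\bv{k\dot a\in h(kg)\dot U}=\bv{k\dot a\in k\,h(g)\dot U}=k\bv{\dot a\in h(g)\dot U}.
\]
So $kg\in S(k\dot a)$ if and only if $g\in S(\dot a)$. Thus $S(k\dot a)=kS(\dot a)$, and we apply Lemma \ref{l:alg} (1).
\end{proof}

\begin{claim}\label{c:hom}
Let $\dot a_0,\dot a_1,\dot a_2\in D$, and let $c\subseteq b_0$ be a condition forcing that these three names denote elements of $\dot A$.
\begin{enumerate}
\item If $c\Vdash\dot a_2=\dot a_0\wedge\dot a_1$, then $c\cap m(\dot a_2)=c\cap m(\dot a_0)\cap m(\dot a_1)$.
\item If $c\Vdash\dot a_1=\neg\dot a_0$, then $c\cap m(\dot a_1)=c\setminus m(\dot a_0)$.
\end{enumerate}
\end{claim}
\begin{proof}
(1) Fix $g\in\Gamma$. Since $c$ forces that $h(g)\dot U$ is an ultrafilter of $\dot A$,
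\[
c\cap\bv{\dot a_2\in h(g)\dot U}=c\cap\bv{\dot a_0\in h(g)\dot U}\cap\bv{\dot a_1\in h(g)\dot U}.
\]
In particular $g$ belongs to the left side if and only if it belongs to the right side. As $g$ was arbitrary,
\[
c\cap S(\dot a_2)=c\cap S(\dot a_0)\cap S(\dot a_1).
\]
Now apply the homomorphism $r$, which fixes $c$.

(2) For every $g$ we have $c\cap\bv{\dot a_1\in h(g)\dot U}=c\setminus\bv{\dot a_0\in h(g)\dot U}$. As in (1), this gives $c\cap S(\dot a_1)=c\setminus S(\dot a_0)$, and we apply $r$.
\end{proof}

Let $\dot W=\{\seq{\dot a,m(\dot a)}\mid\dot a\in D,\ m(\dot a)\neq\emptyset\}$. By Claim \ref{c:equi}, $H\subseteq\sym(\dot W)$, so $\dot W\in\HS$. Hence $W=\dot W^G\cap A$ belongs to $\HS^G$.

Suppose $\dot a,\dot a'\in D$ name the same element of $A$. Some $c\in G$ below $b_0$ forces that both are in $\dot A$ and that $\dot a'=\dot a\wedge\dot a$. By Claim \ref{c:hom} (1), $m(\dot a)\in G$ if and only if $m(\dot a')\in G$. Therefore, for every $\dot a\in D$ with $\dot a^G\in A$,
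\[
\dot a^G\in W\iff m(\dot a)\in G.
\]
Every equation of the form $a_2=a_0\wedge a_1$ or $a_1=\neg a_0$ which holds in $A$ is forced by a condition in $G$. So Claim \ref{c:hom} shows that the characteristic function of $W$ preserves meets and complements. Thus $W$ is an ultrafilter of $A$.
\end{proof}

\section{Choiceless models of $\BPI$ (I)}\label{sec4}
We first describe a symmetric system which serves both here and in Section \ref{sec6}. It depends on the following data in $V$:
\begin{itemize}
\item an infinite cardinal $\la$,
\item a group $F_\alpha$ for each $\alpha<\la$,
\item an ideal $\calJ$ on $\la$ which contains all finite sets, with $\la\notin\calJ$.
\end{itemize}
Let $\Gamma_\alpha=\Fin\times F_\alpha$, and let $\Gamma=\bigoplus_{\alpha<\la}\Gamma_\alpha$ be the group of finitely supported elements of the product. For $g\in\Gamma$, let $\delta_\alpha(g)\in\Fin$ be the first component of $g(\alpha)$. For $e\subseteq\la$ put
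\[
\fix(e)=\{g\in\Gamma\mid g(\alpha)=1\text{ for all }\alpha\in e\}.
\]
These are normal subgroups, and $\fix(e)\cap\fix(e')=\fix(e\cup e')$. So the groups $\fix(e)$ with $e\in\calJ$ generate a normal filter $\calF$. A set $e\in\calJ$ \emph{supports} a name $\dot x$ if $\fix(e)\subseteq\sym(\dot x)$.

Let $\bbB=\bbB(\Gamma)$, take a $(V,\bbB)$-generic $G$, and let $M=\HS^G$. By Theorem \ref{t:bpi}, $M$ satisfies $\BPI$.

For $\alpha<\la$ and $n<\om$ let
\[
b_{\alpha,n}=r(\{g\in\Gamma\mid n\in\delta_\alpha(g)\}).
\]
By Lemma \ref{l:alg} (1), $kb_{\alpha,n}=\Gamma\setminus b_{\alpha,n}$ if $n\in\delta_\alpha(k)$, and $kb_{\alpha,n}=b_{\alpha,n}$ otherwise. In particular $b_{\alpha,n}\ne\emptyset$. Define
\[
\dot x_\alpha=\{\seq{\check n,b_{\alpha,n}}\mid n<\om\},\qquad
\dot d_\alpha=\{\seq{k\dot x_\alpha,\Gamma}\mid k\in\Gamma\},
\]
and let $x_\alpha$ and $d_\alpha$ be the values of these names. Each $k\dot x_\alpha$ is supported by $\{\alpha\}$, and is forced to equal $\dot x_\alpha\sd\delta_\alpha(k)$. So $d_\alpha$ is the coset of $x_\alpha$ in $\p(\om)/\Fin$. Every $\dot d_\alpha$ is fixed by all of $\Gamma$, so $\seq{d_\alpha\mid\alpha<\la}\in M$.

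The next lemma is our version of the flipping argument in \cite[Section 5]{U}. There one finds a flip which fixes a given Cohen condition. Here we only know that two out of infinitely many flips of a condition are compatible, but this is enough.

\begin{lemma}\label{l:fresh}
Suppose $e\in\calJ$ supports $\dot y_0,\dotsc,\dot y_l$, and $\alpha\in\la\setminus e$. Let $\varphi$ be a formula. Then no condition forces that there is exactly one $v\in\dot d_\alpha$ with $\varphi(v,\dot y_0,\dotsc,\dot y_l)$.
\end{lemma}
\begin{proof}
Otherwise there are a condition $b$ and $s\in\Fin$ such that $b$ forces that $\dot x_\alpha\sd\check s$ is the unique such $v$. For $n<\om$ let $z_n\in\Gamma$ have the value $\seq{\{n\},1}$ at $\alpha$ and be trivial elsewhere. Then $z_n\in\fix(e)$, so $z_nb$ forces that the unique such $v$ is $\dot x_\alpha\sd\check s\sd\{\check n\}$. Hence the sets $z_nb$ $(n<\om)$ are pairwise disjoint.

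By Lemma \ref{l:alg} (4), there is a finite $T\subseteq\Gamma$ with $\bigcup_{t\in T}tb=\Gamma$. Since $z_n$ is central in $\Gamma$, we also have $\bigcup_{t\in T}tz_nb=\Gamma$. Considering the identity of $\Gamma$, we see that each $z_nb$ contains $t^{-1}$ for some $t\in T$. This is impossible for infinitely many pairwise disjoint sets.
\end{proof}

\begin{lemma}\label{l:notrans}
The following hold in $M$:
\begin{enumerate}
\item $\p(\om)/\Fin$ has no transversal.
\item The $d_\alpha$ are pairwise distinct. Hence $\la$ injects into $\bbR/\bbQ$.
\item For every function $f$ on $\la$, the set $\{\alpha\mid f(\alpha)\in d_\alpha\}$ is contained in a member of $\calJ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each item follows from Lemma \ref{l:fresh}. For (1), let $e$ support a name $\dot S$ for a transversal, take $\alpha\notin e$, and use the formula $v\in\dot S$. For (2), let $\alpha\ne\beta$ and use $e=\{\beta\}$ and the formula $v=\dot x_\beta$; this gives $x_\beta\notin d_\alpha$. The last assertion of (2) then follows from Lemma \ref{l:reduce}. For (3), let $e$ support a name $\dot f$ for $f$, and use the formula $\seq{\check\alpha,v}\in\dot f$ for each $\alpha\notin e$.
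\end{proof}

For $e\in\calJ$, let $\bbB_e$ be the set of elements of $\bbB$ fixed by $\fix(e)$. If all names in a formula are supported by $e$, then its Boolean value is in $\bbB_e$. Every element of $\bbB_e$ is a union of cosets of $\fix(e)$, so in $V$ we have
\begin{equation}\label{e:size}
\size{\bbB_e}\le2^{\size{\bigoplus_{\alpha\in e}\Gamma_\alpha}}.
\end{equation}

\begin{lemma}\label{l:count}
Let $\mu$ be an infinite cardinal, and suppose that, in $V$, $\size{\bbB_e}^\mu<\la$ for every $e\in\calJ$. Then in $M$ neither $\la$ nor $\bbR/\bbQ$ injects into $\p(\mu)$, and there is no Vitali set.
\end{lemma}
\begin{proof}
Let $f:\la\to\p(\mu)$ be in $M$, and let $e$ support a name $\dot f$ for $f$. For $\alpha<\la$ define $c_\alpha:\mu\to\bbB_e$ in $V$ by
\[
c_\alpha(\xi)=\bv{\exists y\,(\seq{\check\alpha,y}\in\dot f\text{ and }\check\xi\in y)}.
\]
Then $f(\alpha)=\{\xi<\mu\mid c_\alpha(\xi)\in G\}$. By the hypothesis there are $\alpha\neq\beta$ with $c_\alpha=c_\beta$, so $f$ is not injective.

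By Lemma \ref{l:notrans} (2), it follows that $\bbR/\bbQ$ does not inject into $\p(\mu)$. A Vitali set would give an injection from $\bbR/\bbQ$ into $\bbR$, and hence into $\p(\om)\subseteq\p(\mu)$.
\end{proof}

To obtain Dependent Choice we need a chain condition.

\begin{lemma}\label{l:cc}
Let $\nu$ be a regular uncountable cardinal such that $\size{\Gamma_\alpha}<\nu$ for all $\alpha<\la$. Then $\bbB$ satisfies the $\nu$-c.c.
\end{lemma}
\begin{proof}
Suppose the conditions $b_\xi$ $(\xi<\nu)$ are pairwise disjoint. For each $\xi$ choose $t_{\xi,i}\in\Gamma$ $(i<n_\xi)$ with $\bigcup_{i<n_\xi}t_{\xi,i}b_\xi=\Gamma$. Let $s_\xi\subseteq\la$ be the finite set of coordinates at which some $t_{\xi,i}$ is non-trivial. After thinning out, we may assume that $n_\xi=n$ for all $\xi$, that the $s_\xi$ form a $\Delta$-system with root $s$, and that $t_{\xi,i}\restriction s$ does not depend on $\xi$. So we can write
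\[
t_{\xi,i}=\tau_{\xi,i}\,\rho_i,
\]
where $\rho_i$ is trivial outside $s$ and $\tau_{\xi,i}$ is trivial outside $s_\xi\setminus s$. Note that $\tau_{\xi,i}$ and $\tau_{\eta,j}$ commute whenever $\xi\ne\eta$.

Let $N=n^2+1$. For $w:N\to n$ put $g_w=\prod_{\xi<N}\tau_{\xi,w(\xi)}^{-1}$. Call a pair $\seq{w,\xi}$ with $\xi<N$ \emph{good} if $g_w\in\rho_ib_\xi$ for some $i<n$. For fixed $w$ and $i$, there is at most one $\xi$ with $g_w\in\rho_ib_\xi$. So there are at most $n\cdot n^N$ good pairs.

On the other hand, fix $\xi<N$ and $w':N\setminus\{\xi\}\to n$, and let $g'=\prod_{\eta\neq\xi}\tau_{\eta,w'(\eta)}^{-1}$. There is $i<n$ with $g'\in\tau_{\xi,i}\rho_ib_\xi$. If $w$ extends $w'$ by $w(\xi)=i$, then $g_w=\tau_{\xi,i}^{-1}g'\in\rho_ib_\xi$, so $\seq{w,\xi}$ is good. Hence there are at least $N\cdot n^{N-1}$ good pairs. It follows that $N\le n^2$, a contradiction.
\end{proof}

The following is an instance of a known preservation theorem; see Karagila \cite{K}. We include a proof, since our conditions need not have supports.

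\begin{lemma}\label{l:dc}
Let $\nu$ be as in Lemma \ref{l:cc}, and suppose that $\calJ$ is closed under unions of fewer than $\nu$ sets. Then $\DC_\mu$ holds in $M$ for every infinite cardinal $\mu<\nu$ of $M$.
\end{lemma}
\begin{proof}
We begin with a maximum principle for $\HS$.

\begin{claim}\label{c:max}
For all $\dot R,\dot s\in\HS$ there is $\dot y\in\HS$ such that $\bv{\seq{\dot s,\dot z}\in\dot R}\subseteq\bv{\seq{\dot s,\dot y}\in\dot R}$ for every $\dot z\in\HS$.
\end{claim}
\begin{proof}
Write $a(\dot z)=\bv{\seq{\dot s,\dot z}\in\dot R}$. By the $\nu$-c.c., there are $\eta<\nu$ and $\dot z_i\in\HS$ $(i<\eta)$ such that $\bigvee_{i<\eta}a(\dot z_i)$ is the supremum of all $a(\dot z)$ with $\dot z\in\HS$. Take $e\in\calJ$ supporting $\dot R$, $\dot s$ and all the $\dot z_i$. The elements
\[
c_i=a(\dot z_i)\setminus\bigvee_{j<i}a(\dot z_j)
\]
belong to $\bbB_e$, are pairwise disjoint, and have the same supremum as the $a(\dot z_i)$. Let
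\[
\dot y=\{\seq{\dot w,b\cap c_i}\mid i<\eta,\ \seq{\dot w,b}\in\dot z_i,\ b\cap c_i\neq\emptyset\}.
\]
Then $e$ supports $\dot y$, so $\dot y\in\HS$. Each non-empty $c_i$ forces $\dot y=\dot z_i$, so $c_i\subseteq a(\dot y)$ for all $i<\eta$.
\end{proof}

Let $Y,R\in M$ satisfy the hypothesis of $\DC_\mu$ in $M$, and let $\dot R\in\HS$ be a name for $R$. In $V$, choose $\dot y_\xi\in\HS$ by recursion on $\xi<\mu$, applying the claim to $\dot R$ and $\dot s_\xi=\seq{\dot y_\eta\mid\eta<\xi}^\bullet$. By the closure of $\calJ$, each $\dot s_\xi$ is in $\HS$, and so is $\dot f=\seq{\dot y_\xi\mid\xi<\mu}^\bullet$.

Let $f=\dot f^G\in M$. We check by induction on $\xi$ that $\seq{f\restriction\xi,f(\xi)}\in R$. By the induction hypothesis, $f\restriction\xi$ is a sequence from $Y$ which lies in $M$. So there is $\dot z\in\HS$ with $\bv{\seq{\dot s_\xi,\dot z}\in\dot R}\in G$. By the choice of $\dot y_\xi$, we get $\bv{\seq{\dot s_\xi,\dot y_\xi}\in\dot R}\in G$, as required.
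\end{proof}

We can now answer Question \ref{q:main}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\la=(2^\ka)^+$, let every $F_\alpha$ be trivial, and let $\calJ=[\la]^{\le\ka}$. Thus $\Gamma$ is the group of finite flips of $\la\times\om$. The algebra $\bbB$ satisfies the c.c.c.\ by Lemma \ref{l:cc}, so cardinals are preserved. The model $M$ satisfies $\BPI$ by Theorem \ref{t:bpi}, and $\DC_\ka$ by Lemma \ref{l:dc} with $\nu=\ka^+$. By \eqref{e:size} we have $\size{\bbB_e}^\ka\le2^\ka<\la$ for all $e\in\calJ$. So (2) follows from Lemma \ref{l:count}.
\end{proof}

In this model $\p(\bbR)$ can be linearly ordered and the density zero ideal extends to a maximal ideal, since both are consequences of $\BPI$. This answers Questions 1.3 and 1.4 of \cite{KZ}.

\begin{note}
Howard \cite{H} proved that $\BPI$ and \L o\'s's theorem together imply $\AC$, so \L o\'s's theorem fails in the model of Theorem \ref{t:main}. We can say where it first fails. By Usuba \cite[Lemma 3.1]{U}, \L o\'s's theorem holds for all non-empty ultraproducts by an ultrafilter $U$ over $I$ if and only if every $I$-indexed family of non-empty sets has a choice function on some set in $U$. So it holds for every ultrafilter over $\ka$, by $\DC_\ka$. It fails for every uniform ultrafilter over $\ka^+$, by Lemma \ref{l:notrans} (3) and the family $\seq{d_\alpha\mid\alpha<\ka^+}$.
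\end{note}

The failure of choice in our model is witnessed by a well-ordered family. We do not know whether this can be avoided.

\begin{question}
Is $\ZF+\BPI+{}$``every well-ordered family of non-empty sets has a choice function'' consistent with the non-existence of Vitali sets?
\end{question}

\section{Automatic continuity}\label{sec5}
Larson and Zapletal \cite{LZ} showed that a discontinuous additive function on $\bbR$ yields a Vitali set. The next proposition is their argument in the form we need.

\begin{prop}[In $\ZF$]\label{p:auto}
Suppose $\DC$ holds and $\p(\om)/\Fin$ has no transversal. Then every additive map $T$ from a Banach space $X$ to a normed space $Y$ is continuous.
\end{prop}
\begin{proof}
If $\|Tx\|\le C$ whenever $\|x\|\le\varepsilon$, then $\|Tx\|\le C/k$ whenever $\|x\|\le\varepsilon/k$ and $k$ is a positive integer. In that case $T$ is continuous. So suppose that $T$ is unbounded on every ball around $0$. By $\DC$, choose $v_n\in X$ $(n<\om)$ with
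\[
\|v_n\|\le2^{-n}\quad\text{and}\quad\|Tv_n\|>n+\sum_{k<n}\|Tv_k\|.
\]
For $s\subseteq\om$ let $\psi(s)=T(\sum_{n\in s}v_n)$. If $s\sd t$ is finite with maximum $n$, then $\psi(s)-\psi(t)=\sum_{k\in s\sd t}\pm Tv_k$, so $\|\psi(s)-\psi(t)\|>n$.

Consequently, for every coset $d\in\p(\om)/\Fin$ and every real $C$, the set $\{t\in d\mid\|\psi(t)\|\le C\}$ is finite. So $\|\psi\|$ attains its minimum on $d$, and does so at finitely many points. Selecting the lexicographically least of these points from each $d$ gives a transversal, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:auto}]
Take the model $M$ of Theorem \ref{t:main} with $\ka=\om$. Statement (1) holds by Lemma \ref{l:notrans} (1) and Proposition \ref{p:auto}. A coordinate function of a Hamel basis would be a non-zero additive map from $\bbR$ into $\bbQ$. Such a map is not continuous, so (2) holds. By (1), every field automorphism of $\bbC$ is continuous. It therefore fixes $\bbR$ pointwise and sends $i$ to $\pm i$, which gives (3).
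\end{proof}

\begin{cor}
If $\ZFC$ is consistent, then $\ZF+\DC+{}$``the Hahn--Banach theorem'' does not prove that some Banach space has a discontinuous linear functional.
\end{cor}

\section{Choiceless models of $\BPI$ (II)}\label{sec6}
We use the system of Section \ref{sec4} again, with the following data:
\begin{itemize}
\item $\la$ is an uncountable strong limit cardinal,
\item $F_\alpha$ is the free group on generators $a_\xi$ $(\xi<\om+\alpha)$,
\item $\calJ$ is the ideal of bounded subsets of $\la$.
\end{itemize}
Let $M$ be the resulting model of $\ZF+\BPI$. By \eqref{e:size}, in $V$ we have
\begin{equation}\label{e:small}
\size{\bbB_e}^{\om}<\la\qquad(e\in\calJ).
\end{equation}
The free groups play the role of the L\'evy collapse.

\begin{lemma}\label{l:collapse}
Every $\alpha<\la$ is countable in $M$.
\end{lemma}
\begin{proof}
Fix $\alpha$, and regard $F_\alpha$ as a subgroup of $\Gamma$. For $g\in\Gamma$, let $w(g)$ be the reduced word of the $F_\alpha$-component of $g(\alpha)$. We number the positions in a word from $0$. For $n<\om$ and $\xi<\om+\alpha$, put
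\[
A_{n,\xi}=\{g\in\Gamma\mid w(g)\text{ has the letter }a_\xi\text{ at position }n\}
\]
and $c_{n,\xi}=r(A_{n,\xi})$. Let $\dot f$ be the name consisting of the pairs $\seq{\check p,c_{n,\xi}}$, where $p=\seq{n,\xi}$ and $c_{n,\xi}\ne\emptyset$. This name is supported by $\{\alpha\}$. For fixed $n$, the $c_{n,\xi}$ are pairwise disjoint, so $\dot f$ is forced to be a partial function from $\om$ to $\om+\alpha$. To see that it is forced to be onto, fix $\xi$ and a condition $b$. It suffices to find $n$ with $b\cap c_{n,\xi}\ne\emptyset$.

Choose a finite $T\subseteq\Gamma$ with $\bigcup_{t\in T}tb=\Gamma$, and an integer $N$ greater than the length of $w(t)$ for all $t\in T$. Let
\[
E=\{g\in\Gamma\mid w(g)\text{ begins with }a_\xi^N\}.
\]
Fix $\eta\neq\xi$ below $\om+\alpha$. If $w(g)$ does not begin with $a_\xi^{-1}$, then $a_\xi^Ng\in E$, and otherwise $a_\xi^Na_\eta g\in E$. So two translates of $E$ cover $\Gamma$. By Lemma \ref{l:alg} (1) the same is true of $r(E)$, and hence $r(E)\neq\emptyset$. Pick $t\in T$ with $tb\cap r(E)\neq\emptyset$. Then $b\cap r(t^{-1}E)\neq\emptyset$.

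Let $g\in E$. When the product $w(t)^{-1}w(g)$ is reduced, fewer than $N$ letters of $w(g)$ are cancelled. So the first surviving letter of $w(g)$ is $a_\xi$, and its position in $w(t^{-1}g)$ is less than $N$. This shows $t^{-1}E\subseteq\bigcup_{n<N}A_{n,\xi}$. Applying $r$, we get $r(t^{-1}E)\subseteq\bigcup_{n<N}c_{n,\xi}$, so $b$ meets some $c_{n,\xi}$.
\end{proof}

\begin{lemma}\label{l:omega1}
In $M$, $\la=\om_1$, there is no injection from $\om_1$ into $\bbR$, and there is no Vitali set.
\end{lemma}
\begin{proof}
By \eqref{e:small} and Lemma \ref{l:count}, $M$ has no Vitali set and no injection from $\la$ into $\p(\om)$. In particular $\la$ is uncountable in $M$. So $\la=\om_1^M$ by Lemma \ref{l:collapse}.
\end{proof}

The two remaining theorems come from the cases where $\la$ has countable cofinality and where $\la$ is regular.

\begin{proof}[Proof of Theorem \ref{t:fl}]
Let $\la=\beth_\om$, and let $\seq{\la_n\mid n<\om}\in V$ be increasing and cofinal in $\la$. By Lemma \ref{l:omega1}, in $M$ the cardinal $\om_1$ is singular and there is no Vitali set. It remains to write $\p(\om)^M$ as a countable union of countable sets in $M$.

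In $V$, let $C_n$ be the set of all functions $c:\om\to\bbB_{\la_n}$. For $c\in C_n$ put
\[
\dot y_c=\{\seq{\check k,c(k)}\mid k<\om,\ c(k)\neq\emptyset\},
\]
and let $\dot R_n=\{\seq{\dot y_c,\Gamma}\mid c\in C_n\}$. Each $\dot y_c$ with $c\in C_n$ is supported by $\la_n$. Since $\fix(\la_n)$ is a normal subgroup, the set $\bbB_{\la_n}$ is closed under the action of $\Gamma$. So $\Gamma$ fixes every $\dot R_n$, and the sequence of the values $R_n=\dot R_n^G$ belongs to $M$.

For each $n$, the map $c\mapsto\dot y_c^G$ from $C_n$ onto $R_n$ has a name supported by $\la_n$, so it belongs to $M$. By \eqref{e:small} and Lemma \ref{l:collapse}, $C_n$ is countable in $M$. Hence so is $R_n$.

Finally, let $y\in\p(\om)^M$, and take $n$ such that $\la_n$ supports a name $\dot y$ for $y$. The function $c(k)=\bv{\check k\in\dot y}$ belongs to $C_n$, and $y=\dot y_c^G$. Thus $\p(\om)^M=\bigcup_{n<\om}R_n$.
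\end{proof}

\begin{proof}[Proof of Theorem \ref{t:equi}]
Suppose $\la$ is inaccessible. Then Lemma \ref{l:dc} applies with $\nu=\la$, so $M$ satisfies $\DC$. By Theorem \ref{t:bpi} and Lemma \ref{l:omega1}, $M$ is a model of (2).

The converse is a classical argument of Specker \cite{Sp}. Assume (2). By $\DC$, $\om_1$ is regular, so it is regular in $L$. Suppose it is the successor in $L$ of a cardinal $\mu$. Let $x\subseteq\om$ code a well-ordering of type $\mu$. Then $\om_1^{L[x]}=\om_1$, so $L[x]$ contains an injection from $\om_1$ into $\bbR$, contrary to (2). Hence $\om_1$ is a regular limit cardinal in $L$, and so it is inaccessible there.
\end{proof}

Our arguments leave open the status of some other familiar sets of reals.

\begin{question}
Does $\ZF+\DC+\BPI$ imply the existence of a Bernstein set, or of an infinite maximal almost disjoint family of subsets of $\om$?
\end{question}

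\end{document}
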